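\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\EE}{{\cal E}}
\newcommand{\NN}{{\cal N}}
\newcommand{\SSS}{{\cal S}}
\newcommand{\BR}{{\mathbb R}}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}

\begin{document}

\title{Heat kernel and Green function of Schr\"odinger operators with arbitrary positive measure potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators $-A+\nu$, where $A$ is a local Dirichlet operator with Gaussian or sub-Gaussian heat kernel bounds and $\nu$ is a positive measure. No size, doubling or integrability condition is imposed on $\nu$. It may be any smooth measure, and it may encode the Dirichlet condition outside any open set. We prove matching upper and lower estimates for the heat kernel and the Green function, at all points and all times, with constants independent of $\nu$. The exponent in these estimates is computed from capacities of balls. As applications, we obtain two-sided pointwise bounds for solutions of Schr\"odinger equations with measure data, and stability of both kernels under bounded changes of the operator and of the potential.
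\end{abstract}

\section{Introduction}

Let $(E,d)$ be a geodesic metric space with a doubling measure $m$, and let $V(x,r)$ be the measure of the open ball $B(x,r)$. Let $A$ be the generator of a strongly local Dirichlet form $\EE$ whose heat kernel satisfies two-sided estimates with walk dimension $\beta\ge2$ (see Section \ref{sec2.1}). The model example, with $\beta=2$, is a uniformly elliptic divergence form operator on $\BR^n$. Other examples are Laplacians on complete non-compact manifolds of non-negative Ricci curvature, on Carnot groups and on unbounded Sierpi\'nski gaskets. We are concerned with the equation
\begin{equation}\label{eq1.1}
-Au+u\cdot\nu=\mu
\end{equation}
and with the heat kernel $p^\nu_t$ and the Green function $G^\nu$ of $-A+\nu$.

For every positive smooth measure $\nu$, Klimsiak \cite{K} constructed a canonical pointwise version of $G^\nu$, which represents the duality solution of \eqref{eq1.1} for any bounded measure $\mu$. He identified the set $N_\nu$ of poles at which $G^\nu$ vanishes identically, and proved that \eqref{eq1.1} has a strong duality solution if and only if $\mu$ does not charge $N_\nu$. For the Laplacian and function potentials, see Orsina and Ponce \cite{OP}. These results say where the Green function is zero. In the present paper we determine how large it is everywhere else, in the same generality as regards $\nu$, and we do the same for the heat kernel.

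The answer depends on $\nu$ only through the capacity density
\begin{equation}\label{eq1.2}
\theta(x,r)=\frac{r^\beta}{V(x,r)}\inf_{u\in D(\EE)}\Big\{\EE(u,u)+r^{-\beta}\int_Eu^2\,dm+\int_{B(x,r)}(1-\tilde u)^2\,d\nu\Big\},
\end{equation}
where $\tilde u$ is the quasi-continuous version of $u$. For the Dirichlet problem in an open set $D$, this is the normalized capacity of $B(x,r)\setminus D$. For a small $\varepsilon>0$ that does not depend on $\nu$, we put
\begin{equation}\label{eq1.3}
W(x,R)=\int_0^R\theta(x,r)\,\frac{dr}r,\qquad \rho(x)=\inf\{r>0:\theta(x,r)>\varepsilon\}.
\end{equation}
Let $\NN_t(x,y)$ be the least $N$ for which there are points $x=x_0,\dots,x_N=y$ and radii $r_1,\dots,r_N>0$ such that
\begin{equation}\label{eq1.4}
d(x_{i-1},x_i)\le r_i\le\tfrac18\min\{\rho(x_{i-1}),\rho(x_i)\},\qquad \sum_{i=1}^Nr_i^\beta=t.
\end{equation}
Our main result (Theorem \ref{th.main}) states that for every $\nu$, all $x,y\in E$ and all $t>0$,
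\begin{equation}\label{eq1.5}
\frac{c}{V(x,t^{1/\beta})}\,e^{-C\SSS_t(x,y)}\le p^\nu_t(x,y)\le\frac{C}{V(x,t^{1/\beta})}\,e^{-c\,\SSS_t(x,y)},
\end{equation}
where
\begin{equation}\label{eq1.6}
\SSS_t(x,y)=\NN_t(x,y)+W(x,t^{1/\beta})+W(y,t^{1/\beta}).
\end{equation}
The constants $c,C$ do not depend on $\nu$. For $\beta=2$, one may think of $\NN_t$ as a discrete version of the least action $\inf_\gamma\int_0^t(|\dot\gamma|^2+\rho(\gamma)^{-2})\,ds$. The Wiener integrals $W$ measure the cost of leaving the two endpoints.

Under the usual volume condition for transience, which in $\BR^n$ means $n\ge3$, the Green function obeys the same law (Theorem \ref{th.green}):
\[
c\,e^{-C\SSS(x,y)}\le\frac{G^\nu(x,y)}{G(x,y)}\le C\,e^{-c\,\SSS(x,y)}.
\]
Here $G$ is the Green function of $-A$, and $\SSS$ is defined like $\SSS_t$, with no constraint on the time and with $d(x,y)$ in place of $t^{1/\beta}$. This gives two-sided pointwise bounds for the solution of \eqref{eq1.1}.

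Since \eqref{eq1.2} is a variational quantity, the estimates are stable. For instance, let $G_D^{A}$ and $G_D^{\Delta}$ be the Green functions of a uniformly elliptic operator and of the Laplacian in an arbitrary open set $D\subset\BR^n$, $n\ge3$. Then
\[
|x-y|^{n-2}G^A_D(x,y)\le C\big(|x-y|^{n-2}G^\Delta_D(x,y)\big)^\delta,
\]
and conversely, with $C,\delta>0$ depending only on $n$ and the ellipticity constants (Corollary \ref{cor.stab}). This is a quantitative form of the theorem of Littman, Stampacchia and Weinberger \cite{LSW} that all such operators have the same regular boundary points.

The main difficulty is that $\rho$ has no regularity. It may vanish on a dense set, and a ball of small capacity density may contain a labyrinth, or a closed cavity, on a much smaller scale. There is no Harnack inequality for $-A+\nu$, and weighted $L^2$ estimates of Agmon type lose a power of the ratio of the scales involved. We argue on the level of paths instead. For the lower estimate (Section \ref{sec4}) we shortcut a chain until the number of its costly changes of scale is bounded by a multiple of the number of its steps. For the upper estimate (Section \ref{sec5}) we extract a chain from a surviving path of the diffusion, and show that the number of its steps has an exponential moment. The tool is a Lyapunov function that counts the scales at which the potential is large near the current position.

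Two-sided estimates have previously been obtained for particular classes of potentials and domains. The closest result is that of Shen \cite{Shen}. He estimated the fundamental solution of $-\Delta+\nu$ by an Agmon distance when $\nu$ satisfies a scale-invariant Kato condition and a doubling condition. Extensions to rough coefficients and to the landscape function are due to Mayboroda and Poggi \cite{MP} and Poggi \cite{P}. For heat kernels, Kurata \cite{Ku} proved upper bounds for reverse H\"older potentials. Zhang \cite{Z} and Chen and Wang \cite{CW} treated potentials comparable to radial profiles, and Gyrya and Saloff-Coste \cite{GS} treated inner uniform domains. A general lower bound for $G^\nu$ was given by Grigor'yan and Hansen \cite{GH}. To our knowledge, matching estimates for all positive potentials, or for all open sets, were not known even for the Laplacian in $\BR^n$.

Several ingredients have earlier sources. The capacity in \eqref{eq1.2}, the Wiener integral and the estimate of Lemma \ref{lm.wiener} go back, for elliptic operators, to Dal Maso and Mosco \cite{DM}; see also \cite{BDM}. Radii defined by capacity appear in the spectral estimates of Maz'ya and Shubin \cite{MS} and in Aikawa \cite{Ai}. Counting steps of chains is the standard way to describe sub-Gaussian decay \cite{GT}. Our Lyapunov function was suggested by the proofs of Hardy's inequality by Ancona \cite{An} and Wannebo \cite{Wa}.

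As in the usual Gaussian estimates, the constants in the two exponents in \eqref{eq1.5} differ. Thus \eqref{eq1.5} does not give the exact boundary exponents available in special cases such as \cite{GS}. Non-local operators, which are allowed in \cite{K}, and potentials with a negative part are not considered here.

\section{Preliminary results}

\subsection{Dirichlet forms and heat kernels}\label{sec2.1}

Throughout the paper, $(E,d)$ is an unbounded geodesic metric space whose closed balls are compact, and $m$ is a Radon measure with full support such that $V(x,2r)\le CV(x,r)$. The form $(\EE,D(\EE))$ is a regular, strongly local, symmetric Dirichlet form on $L^2(E;m)$. We assume that it has a continuous heat kernel and that, for some $\beta\ge2$,
\begin{equation}\label{eq2.1}
\frac{c}{V(x,t^{1/\beta})}e^{-C(d(x,y)^\beta/t)^{\frac1{\beta-1}}}\le p_t(x,y)\le\frac{C}{V(x,t^{1/\beta})}e^{-c(d(x,y)^\beta/t)^{\frac1{\beta-1}}}.
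\end{equation}
A constant is called \emph{structural} if it depends only on $\beta$ and the constants in these assumptions. The letters $c,C$ denote positive constants, which are structural unless another dependence is indicated.

By doubling, there is a structural $\alpha_0$ such that
\begin{equation}\label{eq2.2}
V(x,R)\le C\Big(\frac{d(x,y)+R}{r}\Big)^{\alpha_0}V(y,r),\qquad 0<r\le R.
\end{equation}
Spheres in a geodesic space are porous, hence $m$-null, so $V$ is continuous.

We use the following standard consequences of \eqref{eq2.1} (see \cite{BGK,GT}). The form is associated with a conservative diffusion $(X,P_x)$, defined for every $x\in E$. Let $\tau_U$ be its exit time from an open set $U$, and let $p^U$ be the kernel of the process killed at $\tau_U$. Then
\begin{equation}\label{eq2.3}
P_x(\tau_{B(x,r)}\le s)\le C\exp(-c\,r/s^{1/\beta}).
\end{equation}
Moreover, for every $L>1$ there is $c_L>0$ such that
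\begin{equation}\label{eq2.4}
p_s^{B(z,R)}(y,y')\ge\frac{c_L}{V(z,R)}\quad\mbox{if}\quad d(z,y),\,d(z,y')\le(1-\tfrac1L)R,\quad \tfrac1LR^\beta\le s\le LR^\beta.
\end{equation}
The latter is the local lower estimate of \cite{BGK}, iterated along geodesics through $z$.

\subsection{Potentials and Feynman--Kac kernels}\label{sec2.2}

A positive smooth measure $\nu$ is of \emph{Kato class} if $\sup_x\int_0^t\!\int_Ep_s(x,y)\,\nu(dy)\,ds\to0$ as $t\to0$. It then has a strict positive continuous additive functional $A^\nu$ \cite[Section 5.1]{FOT}, and for every $x$, every open $U$ and every Borel $h\ge0$,
\begin{equation}\label{eq2.5}
E_x\int_0^{t\wedge\tau_U}h(s,X_s)\,dA^\nu_s=\int_0^t\!\!\int_Up^U_s(x,y)h(s,y)\,\nu(dy)\,ds .
\end{equation}
The \emph{killing time} $\zeta$ is the first time at which $A^\nu$ reaches an independent exponential variable of mean one. We put
\[
P^\nu_tf(x)=E_x[e^{-A^\nu_t}f(X_t)]=E_x[f(X_t);\zeta>t].
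\]
This semigroup has a symmetric kernel $p^\nu_t\le p_t$, which is defined pointwise by requiring the Chapman--Kolmogorov equation to hold everywhere. It decreases as $\nu$ increases.

\begin{definition}
A \emph{potential} is a positive Borel measure $\nu$, not necessarily $\sigma$-finite, that is the limit of an increasing sequence $\{\nu_k\}$ of measures of Kato class. We fix such a sequence and set
\[
p^\nu_t=\inf_kp^{\nu_k}_t,\qquad P^\nu_tf(x)=\int_Ep^\nu_t(x,y)f(y)\,m(dy),\qquad G^\nu=\int_0^\infty p^\nu_t\,dt.
\]
\end{definition}

By monotone convergence of forms, $p^\nu$ is the heat kernel of $\EE(u,u)+\int\tilde u^2\,d\nu$. Potentials are closed under sums, and they include the following measures.
\begin{enumerate}[(a)]
\item $q\cdot m$, for any Borel function $q:E\to[0,\infty]$.
\item Any positive smooth measure, since its restrictions to the sets of a suitable nest are of Kato class \cite{AM}.
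\item The Dirichlet condition outside any open set $D$. Start $X$ from a law equivalent to $m$, and let $\sigma$ be the distribution of its position at the hitting time of $E\setminus D$. Then $\sigma$ is smooth, and $\tilde u=0$ $\sigma$-a.e. if and only if $\tilde u=0$ q.e. on $E\setminus D$ \cite[Section 4.3]{FOT}. We take $\nu=\infty\cdot\sigma$.
\end{enumerate}

For a potential $\nu$ and $\varepsilon>0$ we define $\theta$, $W$ and $\rho=\rho_\varepsilon$ by \eqref{eq1.2} and \eqref{eq1.3}. A system \eqref{eq1.4} is called a \emph{chain} with $N$ steps and duration $t$. We define $\NN_t$ and $\SSS_t$ as in the introduction, with $\inf\emptyset=\infty$ and $e^{-\infty}=0$. Directly from the definition,
\begin{equation}\label{eq2.6}
\NN_t(x,y)\ge\max\{1,d(x,y)/t^{1/\beta}\},\qquad \NN_{t+s}(x,y)\le\NN_t(x,z)+\NN_s(z,y).
\end{equation}
A \emph{dyadic} number is a number $2^k$ with $k\in\mathbb Z$.

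\section{Capacity density and killing}

\begin{lemma}\label{lm.mono}
Let $\nu$ be a potential.
\begin{enumerate}[\rm(i)]
\item If $d(x,x')+r'\le r\le Lr'$, then $\theta(x',r')\le C_L\theta(x,r)$.
\item The densities $\theta_k$ of the measures $\nu_k$ increase to $\theta$.
\item $\theta$ is lower semicontinuous and $\rho$ is upper semicontinuous.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The functional in \eqref{eq1.2} for $(x',r')$ is at most $L^\beta$ times the one for $(x,r)$. It remains to use \eqref{eq2.2}.

(ii) The functionals $J_k$ for $\nu_k$ increase to the functional $J$ for $\nu$. They are convex and lower semicontinuous on the Hilbert space $D(\EE)$, hence weakly lower semicontinuous. Since some $u\in D(\EE)$ equals one on $B(x,r)$, their minimizers form a bounded sequence. A weak limit point $u$ satisfies $J_j(u)\le\lim_k\min J_k$ for each $j$. Hence $\inf J=\lim_k\min J_k$.

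(iii) The same argument applies to the restrictions of $\nu$ to $B(x,r-\delta)$ as $\delta\downarrow0$. Together with the continuity of $V$, this shows that $\theta$ is lower semicontinuous. Consequently, the sets $\{\rho<r\}$ are open.
\end{proof}

It follows from (iii) that $\NN_t$ and $\SSS_t$ are Borel functions.

In the rest of this section and in Sections \ref{sec4} and \ref{sec5}, $\nu$ is of Kato class. For a bounded Borel set $K$, let $A^K$ be the additive functional of $\mathbf 1_K\cdot\nu$, and put
\[
\kappa_K(s)=\int_EE_y[1-e^{-A^K_s}]\,m(dy).
\]
We have $1-e^{-A^K_T}=\int_0^Te^{-(A^K_T-A^K_u)}\,dA^K_u$. So the Markov property and \eqref{eq2.5} give
\begin{equation}\label{eq3.1}
E_y[1-e^{-A^K_{s\wedge\tau_U}}]=\int_0^s\!\!\int_{K}p^U_u(y,z)\,E_ze^{-A^K_{(s-u)\wedge\tau_U}}\,\nu(dz)\,du .
\end{equation}
Taking $U=E$ and integrating in $y$, we get
\begin{equation}\label{eq3.2}
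\kappa_K(s)=\int_0^s\!\!\int_KE_ze^{-A^K_u}\,\nu(dz)\,du .
\end{equation}
Thus $\kappa_K$ is increasing and concave, with $\kappa_K(0)=0$. By its definition, it also increases with $K$.

\begin{lemma}\label{lm.kappa}
If $B=B(x,r)$, then $e^{-1}\kappa_B(r^\beta)\le\theta(x,r)V(x,r)\le\kappa_B(r^\beta)$.
\end{lemma}
\begin{proof}
Let $\alpha=r^{-\beta}$ and $q(y)=\int_0^\infty\alpha e^{-\alpha s}E_y[1-e^{-A^B_s}]\,ds$. By \eqref{eq3.1}, $q$ is the $\alpha$-potential of the finite measure $(1-q)\mathbf 1_B\cdot\nu$. As $q$ is bounded, $q\in D(\EE)$, and $q$ solves the Euler equation of the functional in \eqref{eq1.2}. The minimum therefore equals $\int_B(1-q)\,d\nu=\alpha\int_Eq\,dm$. Hence
\[
\theta(x,r)V(x,r)=\int_0^\infty\alpha e^{-\alpha s}\kappa_B(s)\,ds ,
\]
and the assertion follows because $\kappa_B$ is increasing and concave.
\end{proof}

\begin{lemma}\label{lm.kill}
Let $L>1$. If $R/L\le r\le(1-\frac1L)R$, $d(z,y)\le(1-\frac1L)R$ and $R^\beta/L\le s\le LR^\beta$, then
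\[
P_y(\zeta\le s\wedge\tau_{B(z,R)})\ge c_L\,\theta(z,r).
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq3.1} with $K=B(z,r)$ and $U=B(z,R)$, and keep only $u\in[s/2,s]$. By \eqref{eq2.4} and \eqref{eq3.2}, the probability is at least $c_L\kappa_K(s/2)/V(z,R)$. Now use the concavity of $\kappa_K$, Lemma \ref{lm.kappa} and \eqref{eq2.2}.
\end{proof}

In particular,
\begin{equation}\label{eq3.3}
c\,\theta(z,r)\le P_z(\zeta\le r^\beta\wedge\tau_{B(z,2r)})\le E_zA^\nu_{r^\beta}.
\end{equation}
Hence $\sup_z\theta(z,r)\to0$ as $r\to0$, and $\theta\le C$. By Lemma \ref{lm.mono}(ii), the bound $\theta\le C$ holds for every potential, and so does its consequence
\begin{equation}\label{eq3.4}
W(x,R)\le W(x,r)+C\log(R/r),\qquad r\le R .
\end{equation}
By Lemma \ref{lm.mono}(i), $c\,\theta(x,r)\le\int_r^{2r}\theta(x,s)\,ds/s\le C\theta(x,2r)$. We use this to pass between $W$ and sums over dyadic scales.

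\begin{lemma}\label{lm.wiener}
$P_x(\zeta>R^\beta)\le Ce^{-cW(x,R)}$ for all $x\in E$ and $R>0$.
\end{lemma}
\begin{proof}
Let $R_k=2^{-k}R$ and $T_k=R_k^\beta\wedge\tau_{B(x,R_k)}$. At time $T_{k+1}$ the process is within distance $R_k/2$ of $x$, and at least $R_k^\beta/2$ units of time remain before $R_k^\beta$. By the strong Markov property and Lemma \ref{lm.kill},
\[
P_x(\zeta>T_k)\le(1-c\,\theta(x,R_{k+1}))P_x(\zeta>T_{k+1}).
\]
Iterating and using \eqref{eq3.4}, we get the result.
\end{proof}

\begin{lemma}\label{lm.survive}
Let $R$ be dyadic, and let $a\le R$ be dyadic or zero. Let $\pi$ be the normalized restriction of $m$ to $B(z,a)$ if $a>0$, and $\pi=\delta_z$ if $a=0$. Then
\[
P_\pi(\zeta\le R^\beta\wedge\tau_{B(z,R)})\le C\sum_{a\le 2^k\le R}\theta(z,2^k).
\]
\end{lemma}
\begin{proof}
For dyadic $\ell\in[a,R]$ let $I_\ell=[\ell^\beta,(2\ell)^\beta]$. If $\ell=a$, we extend this interval down to $0$. These intervals cover $(0,R^\beta]$. For each $\ell$, we divide $B(z,R)$ into the sets $K_0=B(z,\ell)$ and $K_j=B(z,2^j\ell)\setminus B(z,2^{j-1}\ell)$, where $j\ge1$ and $2^j\ell\le R$.

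Let $f_u(y)=\int p_u(y',y)\,\pi(dy')$. Then
\[
f_u(y)\le Ce^{-c2^j}/V(z,\ell),\qquad u\in I_\ell,\quad y\in K_j .
\]
For $u\ge\ell^\beta$ this follows from \eqref{eq2.1}. For $u<a^\beta$ it follows from \eqref{eq2.3}, since $f_u(y)=P_y(X_u\in B(z,a))/V(z,a)$.

Let $\Delta_{\ell,j}$ be the increment of $A^{K_j}$ over $I_\ell$. By \eqref{eq3.1}, \eqref{eq3.2}, Lemma \ref{lm.kappa} and \eqref{eq2.2},
\[
E_\pi[1-e^{-\Delta_{\ell,j}}]\le\kappa_{K_j}(|I_\ell|)\sup_{I_\ell\times K_j}f\le C2^{-j}\theta(z,2^j\ell).
\]
The probability in question is at most the sum of the left-hand sides over $\ell$ and $j$.
\end{proof}

\section{The lower estimate}\label{sec4}

\begin{proposition}\label{prop.lower}
There is a structural $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$ and $\nu$ of Kato class, the first inequality in \eqref{eq1.5} holds with constants depending only on $\varepsilon$ and the structural constants.
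\end{proposition}
\begin{proof}
We may assume that $\SSS_t(x,y)<\infty$. Fix a chain \eqref{eq1.4} with $N=\NN_t(x,y)$ steps.

\emph{Step 1. A walk among balls.} A \emph{vertex} $(z,k)$, with $z\in E$ and \emph{level} $k\in\mathbb Z$, stands for the ball $B(z,2^k)$. A \emph{vertical edge} joins $(z,k-1)$ and $(z,k)$. A \emph{horizontal edge} joins $(z,k)$ and $(z',k)$, where $d(z,z')\le2^k$. In both cases the \emph{weight} of the edge is $2^{k\beta}$.

Define $k_i$ by $2^{k_i-1}<r_i\le2^{k_i}$, and let $k^*=\max_i k_i$. Consider the following walk. It rises vertically at $x_0$ from level $-\infty$ to level $k_1$, passes horizontally to $(x_1,k_1)$, goes vertically to $(x_1,k_2)$, passes horizontally to $(x_2,k_2)$, and so on. Finally it descends at $x_N$ from level $k_N$ to $-\infty$. Its total weight is at most $Ct$. Since $2^{k_i+2}<8r_i$, every vertex $(z,k)$ of the walk satisfies
\begin{equation}\label{eq4.1}
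\theta(z,2^j)\le\varepsilon\quad\mbox{for all }j\le k+2 .
\end{equation}

\emph{Step 2. Shortcuts.} For $k\le k^*$, a \emph{$k$-excursion} is a maximal portion of the walk below level $k$, together with the vertical edges joining it to level $k$. There is one initial and one final $k$-excursion, and the others are called \emph{interior}. Any two excursions are nested or have no common edge.

We call a $k$-excursion \emph{short} if the sum of the $r_i$ over its horizontal edges is at most $2^k$, and \emph{long} otherwise. The number of long excursions, over all levels, is at most
\[
\sum_{i=1}^N\sum_{k>k_i}r_i2^{-k}\le N .
\]
Replace each maximal short interior excursion by the horizontal edge joining its end vertices. Every interior excursion contains a horizontal edge, so the new walk has at most $N$ horizontal edges.

A remaining vertical edge between levels $k-1$ and $k$ is an end edge of a $k$-excursion which is long, initial or final. At most $2N$ such edges belong to long excursions. We call the other ones \emph{free}. Thus a free edge is either the last edge of a short initial $k$-excursion, in which case it lies at a point $z$ with $d(z,x)\le2^k$, or the first edge of a short final $k$-excursion, in which case $d(z,y)\le2^k$. There is at most one free edge of each kind for each $k$.

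The weight of a new horizontal edge is at least the sum of the $r_i^\beta$ that it replaces, and it equals the weight of one of the removed vertical edges. So the total weight of the new walk lies in $[t,Ct]$. To each edge we assign a duration proportional to its weight, in such a way that the total duration is $t$.

Cut the new walk at a vertex $v$ of level $k^*$, and reverse the second part. We obtain a walk from $x$ to $v$ and a walk from $y$ to $v$. In each of them, all free edges are traversed upwards. We describe the treatment of the first walk; the second is treated in the same way.

\emph{Step 3. Moves.} The free edges form at most $3N+1$ runs of consecutive edges, each run lying at a single point $z$. To the free edge with upper end $(z,k)$ attach the number $\theta(z,2^k)$. It is at most $\varepsilon$, and also at most $C\theta(x,2^{k+1})$. So the sum of all these numbers is at most $CW(x,t^{1/\beta})+C$.

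Cut each run, starting from the top, into pieces with sum at most $2\varepsilon$, all but the last having sum greater than $\varepsilon$. These pieces, and the edges that are not free, are called \emph{moves}. The first move is an infinite piece which starts from the point $x$ itself. The number $J$ of moves in both walks satisfies
\begin{equation}\label{eq4.2}
J\le C\varepsilon^{-1}\SSS_t(x,y).
\end{equation}

Consider a move from a ball $B$ with centre $z$ (or from $B=\{x\}$) to a ball $B'$. Let $b$ be the larger of the two radii, and let $U=B(z,4b)$. Then $B\cup B'\subset B(z,2b)$, the measure $m(B')$ is comparable to $V(z,b)$, and the duration $s$ of the move lies in $[cb^\beta,2b^\beta]$. By \eqref{eq2.4}, there is a structural $c_1\in(0,1)$ such that
\[
p^U_s\ge2c_1/m(B')\quad\mbox{on }B\times B'.
\]
Let $\pi,\pi'$ be the normalized measures on $B,B'$. By Lemma \ref{lm.survive}, \eqref{eq4.1} and the choice of the pieces,
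\[
\int\!\!\int(p^U_s-p^\nu_s)^+(u,u')\,\pi(du)\,m(du')\le P_\pi(\zeta\le s\wedge\tau_U)\le C\varepsilon .
\]
Call a pair $(u,u')\in B\times B'$ \emph{bad} if $p^\nu_s(u,u')<c_1/m(B')$. If $\varepsilon_0$ is a sufficiently small structural constant, the bad pairs have $\pi\otimes\pi'$-measure at most $1/8$. Therefore the set
\[
Q'=\big\{u'\in B':\pi\{u:(u,u')\mbox{ is bad}\}\le1/2\big\}
\]
satisfies $\pi'(Q')\ge3/4$.

\emph{Step 4. Propagation.} Suppose that a function $f\ge0$ satisfies $f\ge a/m(B)$ on a set of $\pi$-measure at least $3/4$. Then $P^\nu_sf\ge(c_1a/4)/m(B')$ on $Q'$. For the first move we have directly $p^\nu_s(x,\cdot)\ge c_1/m(B')$ on $Q'$.

Let $B_v$ be the ball of the vertex $v$. Let the first walk have $J_1$ moves and duration $t_1$. By induction,
\[
p^\nu_{t_1}(x,\cdot)\ge(c_1/4)^{J_1}/m(B_v)
\]
on three quarters of $B_v$. The analogous bound holds for $p^\nu_{t-t_1}(y,\cdot)$. By the Chapman--Kolmogorov equation,
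\[
p^\nu_t(x,y)\ge\tfrac12(c_1/4)^J/m(B_v).
\]
The radius of $B_v$ is at most $2t^{1/\beta}$, and its centre is within $Nt^{1/\beta}$ of $x$. Hence $m(B_v)\le CN^{\alpha_0}V(x,t^{1/\beta})$. Together with \eqref{eq4.2}, this completes the proof.
\end{proof}

\section{The upper estimate}\label{sec5}

For a path of $X$, the \emph{size} of a compact time interval $I$ is
\[
s(I)=\max\{\operatorname{diam}X(I),|I|^{1/\beta}\}.
\]
We call $I$ \emph{$\eta$-admissible} if $64s(I)\le\rho_\eta(X_u)$ for all $u\in I$. Subintervals of an $\eta$-admissible interval are $\eta$-admissible.

For $r>0$, the \emph{$r$-partition} of the time axis is given by
\[
\sigma_0=0,\qquad\sigma_{i+1}=(\sigma_i+r^\beta)\wedge\inf\{u>\sigma_i:d(X_{\sigma_i},X_u)\ge r/2\}.
\]
Its intervals have size at most $r$. Put $n_r(s)=\min\{i:\sigma_i\ge s\}$. By \eqref{eq2.3}, there is a structural integer $\lambda\ge1$ such that $E_xe^{-\lambda\sigma_1/r^\beta}\le e^{-2}$ for all $x$ and $r$. By the strong Markov property,
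\begin{equation}\label{eq5.1}
P_x(n_r(s)>i)\le\exp(\lambda s/r^\beta-2i),\qquad i\ge0.
\end{equation}

We first show that a partition into admissible intervals produces a chain.

\begin{lemma}\label{lm.chain}
There is a structural $C_1$ with the following property. For every $\varepsilon>0$ there is $\eta\in(0,1)$, depending only on $\varepsilon$ and the structural constants, such that if $[0,t]$ is divided into at most $N$ intervals which are $\eta$-admissible, and $n_r(t)\le\lambda N$ for $r=(t/N)^{1/\beta}$, then $\NN_t(X_0,X_t)\le C_1N$.
\end{lemma}
\begin{proof}
Take the common refinement of the given partition and the $r$-partition. It has at most $(\lambda+1)N$ intervals, all $\eta$-admissible, with sizes $s_i\in(0,r]$. Hence
\[
M:=t^{-1}\sum_is_i^\beta\in[1,\lambda+1].
\]
Let $y_{i-1},y_i$ be the positions of the path at the ends of the $i$-th interval. Fix an integer $q$ with $q^{\beta-1}\ge3^\beta(\lambda+1)$, and divide a geodesic from $y_{i-1}$ to $y_i$ into $q$ equal parts.

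We claim that, for small $\eta$, the ball of radius $s_i/q$ about each division point contains a point $z$ with $\rho_\varepsilon(z)\ge8s_i$. Choose a dyadic $a\in[2s_i,4s_i)$, and let $R=16a$. Then $R<\rho_\eta(y_{i-1})$. If $z\in B(y_{i-1},2s_i)$ and $\rho_\varepsilon(z)<8s_i$, then by \eqref{eq3.3},
\[
P_z(\zeta\le R^\beta\wedge\tau_{B(y_{i-1},R)})\ge c\varepsilon .
\]
By Lemma \ref{lm.survive}, the average of this probability over $B(y_{i-1},a)$ is at most $C\eta$. So such points $z$ form a set of measure at most $C(\eta/\varepsilon)V(y_{i-1},a)$. By \eqref{eq2.2}, the claim follows if $\eta/\varepsilon$ is small enough. We also take $\eta\le\varepsilon$, so that $\rho_\varepsilon\ge8s_i$ at $y_{i-1}$ and $y_i$.

Join $y_{i-1}$ to $y_i$ through the points just found, by $q$ steps of radius $s_i'=s_i(Mq)^{-1/\beta}$. We have $3s_i/q\le s_i'\le s_i$ and $\sum_iq(s_i')^\beta=t$. This is a chain of duration $t$ with at most $q(\lambda+1)N$ steps.
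\end{proof}

The next proposition is the key to the upper estimate. A path approaching a wall needs an unbounded number of admissible intervals before it is killed. The weight $w$ compensates for this.

\begin{proposition}\label{prop.lyap}
Let $\eta\in(0,1)$ and $t>0$. There are a function $w:E\to(0,1]$ and a functional $Z^*$ of the path with the following properties, in which $\delta,C>0$ depend only on $\eta$ and the structural constants.
\begin{enumerate}[\rm(i)]
\item $[0,t]$ is divided into at most $Z^*$ intervals which are $\eta$-admissible.
\item $E_x[e^{\delta Z^*}w(X_t);\zeta>t]\le C$ for all $x\in E$.
\item $P_x(\zeta>t/2)\le Cw(x)$ for all $x\in E$.
\end{enumerate}
\end{proposition}
\begin{proof}
In this proof constants may depend on $\eta$. Let $\zeta'$ be the killing time for the potential $\nu+t^{-1}m$. The function $\theta$ continues to refer to $\nu$.

\emph{Step 1. Counting scales.} Let $r_k=32^{-k}t^{1/\beta}$, and let $\eta_0>0$ be a small structural multiple of $\eta$. Put $F_0=E$, and for $k\ge1$ let $F_k$ be the closure of $\{z:\theta(z,r_k/32)>\eta_0\}$. By \eqref{eq3.3}, only finitely many $F_k$ are non-empty. Set
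\[
\varphi_k=\big(1-d(\cdot,F_k)/r_k\big)^+,\qquad g_k=\sum_{j=0}^k\varphi_j,\qquad g=\sum_{j=0}^\infty\varphi_j .
\]
The function $g$ is bounded and continuous. Let $k(x)=\max\{k:\varphi_k(x)>0\}$.

If $k\ge1$ and $\varphi_k(x)>0$, then $\theta(x,r)\ge c$ for $r\in[2r_k,4r_k]$ by Lemma \ref{lm.mono}(i). Hence $g(x)\le1+CW(x,t^{1/\beta})$. By Lemma \ref{lm.wiener} and \eqref{eq3.4}, assertion (iii) holds for
\[
w=e^{-bg},
\]
provided that $b>0$ is small enough. We shall fix $b$ in Step 4.

\emph{Step 2. A chance of being killed.} For the process started at $x$, write $k=k(x)$ and define
\[
H=r_k^\beta\wedge\tau_{B(x,3r_k)}\wedge\inf\{u:g_k(X_u)\le g(x)-1/4\}.
\]
Note that $g_k(x)=g(x)$. We claim that there is $c_0\in(0,1/2]$ such that
\begin{equation}\label{eq5.2}
P_x(\zeta'\le H)\ge c_0,\qquad x\in E .
\end{equation}
If $k=0$, then $g_k\equiv1$, and \eqref{eq5.2} follows from \eqref{eq2.3} and the presence of the term $t^{-1}m$.

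If $k\ge1$, choose $z$ with $\theta(z,r_k/32)>\eta_0$ and $d(x,z)<d(x,F_k)+r_k/16$. Let $U=B(z,d(x,z)+r_k/16)$. Then $U\subset B(x,3r_k)$. On $U$ we have
\[
\varphi_k\ge\varphi_k(x)-\frac18,\qquad\sum_{j<k}|\varphi_j-\varphi_j(x)|\le\sum_{j<k}\frac{3r_k}{r_j}\le\frac3{31}<\frac18 .
\]
Therefore $H\ge r_k^\beta\wedge\tau_U$, and \eqref{eq5.2} follows from Lemma \ref{lm.kill}.

\emph{Step 3. Rounds.} A \emph{round} started at $x$ ends at the time
\[
S=H\wedge\inf\Big\{u:X_u\in\bigcup_{j>k}F_j\Big\},\qquad k=k(x).
\]
Clearly $S>0$. If $S<H$, then $g(X_S)\ge g_k(X_S)+1\ge g(x)+3/4$. So by \eqref{eq5.2},
\begin{equation}\label{eq5.3}
P_x\big(\zeta'\le S\ \mbox{ or }\ g(X_S)\ge g(x)+3/4\big)\ge c_0 .
\end{equation}

For $u\le S$, the point $X_u$ is a limit of points lying outside $\bigcup_{j>k}F_j$. By Lemma \ref{lm.mono}(i), $\theta(X_u,r)\le C\eta_0\le\eta$ for all $r\le r_{k+1}/64$, where $C$ is structural. This determines $\eta_0$, and it shows that $\rho_\eta(X_u)\ge2^{-11}r_k$.

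We divide the round by the $r$-partition with $r=2^{-17}r_k$. The resulting intervals are $\eta$-admissible. Since $S\le r_k^\beta$, by \eqref{eq5.1} their number $n$ satisfies
\begin{equation}\label{eq5.4}
E_xe^{n}\le C .
\end{equation}

\emph{Step 4. Stages.} Choose $b\le c_0$ so small that (iii) holds, and then choose $K$ so large that $e^{-bK}\le c_0/10$. A \emph{stage} started at $x$ ends at the time
\[
T=H\wedge\inf\{u:g(X_u)\ge g(x)+K\}.
\]
Throughout the stage,
\begin{equation}\label{eq5.5}
g(x)-1/4\le g(X_u)\le g(x)+K .
\end{equation}
On $\{T<\zeta'\}$, either $H<\zeta'$ or $g(X_T)=g(x)+K$. Hence, by \eqref{eq5.2},
\begin{equation}\label{eq5.6}
E_x[w(X_T);T<\zeta']\le\big((1-c_0)e^{b/4}+e^{-bK}\big)w(x)\le(1-c_0/2)w(x).
\end{equation}

We divide the stage into successive rounds, each defined relative to its own starting point, the last one being cut off at $T$. We divide each round as in Step 3. Let $R$ be the number of rounds, and $Z$ the number of admissible intervals, that begin before $T\wedge\zeta'$.

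Let $h$ be an integer with $3h/4>K+1/4$. Suppose that the event in \eqref{eq5.3} occurs in $h$ consecutive rounds. By \eqref{eq5.5}, the time $T\wedge\zeta'$ has then been reached by the end of these rounds. By the strong Markov property,
\[
P_x(R>ih)\le(1-c_0^h)^i,\qquad i\ge1.
\]
By \eqref{eq5.4} and the strong Markov property, for all integers $j,N\ge1$,
\[
P_x(Z>N)\le P_x(R>j)+C^je^{-N}.
\]
Taking for $j$ a small multiple of $N$, we get $P_x(Z>N)\le Ce^{-cN}$. Consequently $\sup_xE_x[e^{\delta Z}-1]\to0$ as $\delta\to0$, at a rate depending only on $\eta$ and the structural constants. By \eqref{eq5.5} and \eqref{eq5.6}, we can fix $\delta>0$ such that, for all $x$,
\begin{equation}\label{eq5.7}
E_xe^{\delta Z}\le2,\qquad E_x[e^{\delta Z}w(X_T);T<\zeta']\le(1-c_0/4)w(x).
\end{equation}

\emph{Step 5. Iteration.} Let $0=T_0<T_1<\dots$ be the ends of successive stages, and let $Z_1,Z_2,\dots$ be the corresponding values of $Z$. By \eqref{eq5.7},
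\[
E_x[e^{\delta(Z_1+\dots+Z_i)}w(X_{T_i});T_i<\zeta']\le(1-c_0/4)^i .
\]
Since $\inf w>0$, almost surely $T_i\ge\zeta'$ for some $i$.

Let $Z^*$ be the number of intervals of the above construction that begin before $t$, and let $Z^*=\infty$ if they do not cover $[0,t]$. This is a functional of the path alone, and (i) holds. On $\{T_i\le t<T_{i+1}\}\cap\{t<\zeta'\}$ we have $Z^*\le Z_1+\dots+Z_{i+1}$ and, by \eqref{eq5.5}, $w(X_t)\le e^{b/4}w(X_{T_i})$. Therefore
\[
E_x[e^{\delta Z^*}w(X_t);\zeta'>t]\le2e^{b/4}\sum_{i=0}^\infty(1-c_0/4)^i .
\]
The left-hand side equals $e^{-1}E_x[e^{\delta Z^*}w(X_t);\zeta>t]$, which proves (ii).
\end{proof}

\begin{proposition}\label{prop.upper}
For every $\varepsilon>0$ and $\nu$ of Kato class, the second inequality in \eqref{eq1.5} holds with constants depending only on $\varepsilon$ and the structural constants.
\end{proposition}
\begin{proof}
Write $V_x=V(x,t^{1/\beta})$. Take $\eta$ from Lemma \ref{lm.chain}, and apply Proposition \ref{prop.lyap} at time $t/2$. For an integer $N\ge1$, let $D_x=\{z:\NN_{t/2}(x,z)>C_1N\}$. If $X_0=x$ and $X_{t/2}\in D_x$, then by Lemma \ref{lm.chain} either $Z^*>N$, or $n_r(t/2)>\lambda N$ with $r^\beta=t/(2N)$. By \eqref{eq5.1}, the latter event has probability at most $e^{-\lambda N}$. Hence
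\[
\int_{D_x}p^\nu_{t/2}(x,z)w(z)\,m(dz)\le Ce^{-cN}.
\]
By the Chapman--Kolmogorov equation, \eqref{eq2.1} and Proposition \ref{prop.lyap}(iii),
\[
p^\nu_{t/2}(z,y)\le CP_z(\zeta>t/4)/V_y\le Cw(z)/V_y .
\]
If $\NN_t(x,y)>2C_1N$, then $E=D_x\cup D_y$ by \eqref{eq2.6}. Integrating $p^\nu_{t/2}(x,z)p^\nu_{t/2}(z,y)$ over these two sets gives $p^\nu_t(x,y)\le Ce^{-cN}(V_x^{-1}+V_y^{-1})$. For $\NN_t(x,y)\le2C_1$ we simply use $p^\nu_t\le p_t$. Thus in all cases
\[
p^\nu_t(x,y)\le C(V_x^{-1}+V_y^{-1})e^{-c\,\NN_t(x,y)}.
\]
Similarly, Lemma \ref{lm.wiener} and \eqref{eq3.4} yield
\[
p^\nu_t(x,y)\le CV_y^{-1}e^{-cW(x,t^{1/\beta})},\qquad p^\nu_t(x,y)\le CV_x^{-1}e^{-cW(y,t^{1/\beta})}.
\]
We take the geometric mean of these three bounds. It remains to note that $V_x/V_y\le C\NN_t(x,y)^{\alpha_0}$ by \eqref{eq2.2} and \eqref{eq2.6}, and that this factor is absorbed by the exponential.
\end{proof}

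\section{General potentials and equations with measure data}

\subsection{Heat kernel}

\begin{theorem}\label{th.main}
There is a structural $\varepsilon_0>0$ such that for every $\varepsilon\in(0,\varepsilon_0]$ there are $c,C>0$, depending only on $\varepsilon$ and the structural constants, with the following property. For every potential $\nu$, all $x,y\in E$ and all $t>0$,
\[
\frac{c}{V(x,t^{1/\beta})}\,e^{-C\SSS_t(x,y)}\le p^\nu_t(x,y)\le\frac{C}{V(x,t^{1/\beta})}\,e^{-c\,\SSS_t(x,y)}.
\]
\end{theorem}
\begin{proof}
By Propositions \ref{prop.lower} and \ref{prop.upper}, the estimates hold for each $\nu_k$, with constants independent of $k$. We mark the quantities associated with $\nu_k$ by the superscript $k$. It suffices to show that $\SSS^k_t(x,y)\nearrow\SSS_t(x,y)$.

By Lemma \ref{lm.mono}(ii), $W^k\nearrow W$ and $\rho^k\searrow\rho$. Hence $\NN^k_t$ increases and is at most $\NN_t$. Suppose that $\NN^k_t(x,y)=N$ for all large $k$. The corresponding chains $(x_i^k,r_i^k)$ stay in a compact set, so along a subsequence they converge to some $(x_i,r_i)$. By Lemma \ref{lm.mono}(iii), for every $j$,
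\[
\rho^j(x_i)\ge\limsup_k\rho^j(x^k_i)\ge\limsup_k\rho^k(x^k_i)\ge8r_i .
\]
Thus $\rho(x_i)\ge8r_i$, and likewise $\rho(x_{i-1})\ge8r_i$. After deleting the steps of radius zero, we obtain a chain for $\nu$. Hence $\NN_t(x,y)\le N$.
\end{proof}

From now on $\varepsilon\in(0,\varepsilon_0]$ is fixed, and constants may depend on it. Put $\NN_t(x)=\inf_y\NN_t(x,y)$.

\begin{corollary}\label{cor.surv}
For every potential $\nu$, all $x\in E$ and all $t>0$,
\[
c\,e^{-C(\NN_t(x)+W(x,t^{1/\beta}))}\le P^\nu_t1(x)\le C\,e^{-c(\NN_t(x)+W(x,t^{1/\beta}))}.
\]
In particular, $P^\nu_t1(x)=0$ if and only if $W(x,1)=\infty$.
\end{corollary}
\begin{proof}
For the upper bound, we integrate the estimate of Theorem \ref{th.main}, using the inequality $2\NN_t(x,y)\ge\NN_t(x)+d(x,y)/t^{1/\beta}$. For the lower bound, note that
\[
p^\nu_{2t}(x,x)=\int_Ep^\nu_t(x,y)^2\,m(dy)\le CP^\nu_t1(x)/V(x,t^{1/\beta}),
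\]
and that $\NN_{2t}(x,x)\le2\NN_t(x)$. Then apply Theorem \ref{th.main} and \eqref{eq3.4}. Finally, if $W(x,1)<\infty$, then $\theta(x,r)\to0$ as $r\to0$ by Lemma \ref{lm.mono}(i). So $\rho(x)>0$ and $\NN_t(x)<\infty$.
\end{proof}

\subsection{Green function}

Here we assume in addition that, for some $\alpha>\beta$,
\begin{equation}\label{eq6.1}
V(x,R)\ge c(R/r)^\alpha V(x,r),\qquad 0<r\le R,
\end{equation}
and we count the constants in \eqref{eq6.1} as structural. By \eqref{eq2.1}, $G(x,y)$ is then comparable to $d(x,y)^\beta/V(x,d(x,y))$. For $x\ne y$ we put
\[
\NN(x,y)=\inf_{t>0}\NN_t(x,y),\qquad\SSS(x,y)=\NN(x,y)+W(x,d(x,y))+W(y,d(x,y)).
\]

\begin{theorem}\label{th.green}
Assume \eqref{eq6.1}. For every potential $\nu$ and all $x\ne y$,
\[
c\,G(x,y)\,e^{-C\SSS(x,y)}\le G^\nu(x,y)\le C\,G(x,y)\,e^{-c\,\SSS(x,y)}.
\]
\end{theorem}
\begin{proof}
Write $d=d(x,y)$. By \eqref{eq2.6} and \eqref{eq3.4},
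\[
\SSS_t(x,y)\ge\tfrac12\SSS(x,y)+\tfrac12d/t^{1/\beta}-C\log^+(d/t^{1/\beta}).
\]
We insert this in Theorem \ref{th.main} and integrate in $t$. By \eqref{eq2.2} and \eqref{eq6.1}, this gives the upper bound.

For the lower bound, assume that $\SSS(x,y)<\infty$, and take a chain from $x$ to $y$ with $N=\NN(x,y)$ steps. We first shorten its largest steps. Summing over dyadic $\ell$, we have $\sum_\ell\sum_{i:r_i<\ell}r_i/\ell\le2N$. Hence there is a dyadic $\ell\in[3d,6\cdot2^{6N}d]$ with
\[
\sum_{i:r_i<\ell}r_i\le\ell/3 .
\]
If some radii are at least $\ell$, let $i$ and $j$ be the first and the last index of such a radius. Then $d(x_{i-1},x_j)\le\ell$, and $\rho\ge8\ell$ at both points. So we may replace the steps $i,\dots,j$ by a single step of radius $\ell$.

We thus have a chain with at most $N$ steps whose largest radius $r^*$ lies in $[d/N,\ell]$. Let $t_0\le N\ell^\beta$ be its duration. At an endpoint of the largest step we may insert a stationary step of any radius not exceeding $r^*$. Hence $\NN_t(x,y)\le N+1$ for $t\in[t_0,t_0+(r^*)^\beta]$. For these $t$ we have $t^{1/\beta}\le C^Nd$, so $\SSS_t(x,y)\le C\SSS(x,y)$ by \eqref{eq3.4}. Theorem \ref{th.main} and \eqref{eq2.2} now give
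\[
G^\nu(x,y)\ge\frac{c\,(d/N)^\beta}{V(x,C^Nd)}\,e^{-C\SSS(x,y)}\ge c\,G(x,y)\,e^{-C'\SSS(x,y)}.\qedhere
\]
\end{proof}

In particular, $G^\nu(x,y)>0$ if and only if both Wiener integrals converge and $x,y$ can be joined by a chain. This describes the components on which the strong maximum principle holds.

We now return to \eqref{eq1.1}. Let $\nu$ be smooth, and let $\mu$ be a bounded Borel measure. Following \cite{K}, put $\check R^\nu f(x)=E_x\int_0^\infty e^{-A^\nu_t}f(X_t)\,dt$, where $A^\nu=\sup_kA^{\nu_k}$. A \emph{duality solution} is a function $u$ such that $\int uf\,dm=\int\check R^\nu f\,d\mu$ whenever $|f|$ has a bounded Green potential. A \emph{strong duality solution} is a quasi-continuous $u\in L^1(E;\nu)$ such that $u+G(u\cdot\nu)=G\mu$ $m$-a.e.

We use three results of \cite{K}. The duality solution exists and is unique \cite[Theorem 4.3]{K}. The set $N_\nu$ is polar, and it consists of those $x$ for which $P_x$-a.s. $A^\nu_t=\infty$ for all $t>0$ \cite[Proposition 3.2]{K}. A strong duality solution exists if and only if $|\mu|(N_\nu)=0$ \cite[Theorem 5.6]{K}.

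\begin{corollary}
Assume \eqref{eq6.1}. Let $\nu$ be a positive smooth measure, and let $\mu$ be a bounded Borel measure.
\begin{enumerate}[\rm(i)]
\item If $\mu\ge0$, then the duality solution of \eqref{eq1.1} satisfies, for $m$-a.e. $x$,
\[
c\int_EG(x,y)e^{-C\SSS(x,y)}\,\mu(dy)\le u(x)\le C\int_EG(x,y)e^{-c\,\SSS(x,y)}\,\mu(dy).
\]
\item A strong duality solution exists if and only if $\int_0^1\theta(x,r)\,dr/r<\infty$ for $|\mu|$-a.e. $x$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $\check R^\nu f(x)=\int G^\nu(x,y)f(y)\,m(dy)$ for every $x$. By symmetry and Fubini's theorem, $\int G^\nu(\cdot,y)\,\mu(dy)$ is the duality solution. So (i) follows from Theorem \ref{th.green}. By Corollary \ref{cor.surv}, $N_\nu=\{x:W(x,1)=\infty\}$, which gives (ii).
\end{proof}

\subsection{Stability and examples}

\begin{corollary}\label{cor.stab}
Let $\hat\EE$ be a second form on $(E,d,m)$, with the same domain as $\EE$, which satisfies the assumptions of Section \ref{sec2.1} with the same $\beta$. Let $\nu,\hat\nu$ be potentials. Suppose that $L^{-1}\EE\le\hat\EE\le L\EE$ and $L^{-1}\nu\le\hat\nu\le L\nu$. Then there are $C,\delta>0$, depending only on $L$ and the structural constants of the two forms, such that
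\[
V(x,t^{1/\beta})\,\hat p^{\,\hat\nu}_t(x,y)\le C\big(V(x,t^{1/\beta})\,p^\nu_t(x,y)\big)^\delta .
\]
If \eqref{eq6.1} holds, then also $\hat G^{\hat\nu}/G\le C(G^\nu/G)^\delta$ off the diagonal.
\end{corollary}
\begin{proof}
By \eqref{eq1.2}, $\hat\theta\ge\theta/L$. Hence $\hat W\ge W/L$ and $\hat\rho_{\varepsilon/L}\le\rho_\varepsilon$. Thus the exponent for $(\hat\EE,\hat\nu)$ with threshold $\varepsilon/L$ is at least $1/L$ times the exponent for $(\EE,\nu)$ with threshold $\varepsilon$. For small $\varepsilon$, we apply the upper estimates of Theorems \ref{th.main} and \ref{th.green} to the first pair, and the lower estimates to the second.
\end{proof}

Uniformly elliptic divergence form operators on $\BR^n$ satisfy \eqref{eq2.1} by Aronson's theorem \cite{Ar}. Taking for $\nu=\hat\nu$ the Dirichlet condition outside $D$, we obtain the inequality stated in the introduction.

The following examples, for the Laplacian in $\BR^n$, show that neither kind of term in $\SSS_t$ can be dropped.

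\begin{example}
Let $n\ge3$ and $\nu=a|x|^{-2}\,dx$, with $a>0$ small. Take $u=0$ in \eqref{eq1.2} for the upper bound, and use Hardy's inequality for the lower bound. This shows that $\theta(x,r)$ is comparable to $a\min\{1,r^2/|x|^2\}$. Hence $\rho\equiv\infty$, and $\NN_t(x,y)$ is comparable to $1+|x-y|^2/t$, as in the free case. The whole effect of the potential is carried by $W(x,\sqrt t)$, which is comparable to $a\log(1+t/|x|^2)$.
\end{example}

\begin{example}
Let $\nu$ be the Dirichlet condition outside an open set $D$, and let $\delta_D(x)=\operatorname{dist}(x,E\setminus D)$. Suppose that $D$ satisfies the capacity density condition, i.e. $\theta(x,r)\ge c$ for $r\ge2\delta_D(x)$. For $\varepsilon<c$ we then have $\delta_D\le\rho\le2\delta_D$ in $D$, and $1+W(x,R)$ is comparable to $1+\log^+(R/\delta_D(x))$. Moreover, $\NN(x,y)$ is comparable to one plus the quasihyperbolic distance between $x$ and $y$. This distance can be arbitrarily large while both Wiener integrals stay bounded, as it is for two rooms joined by a narrow corridor. For a general open set, Theorems \ref{th.main} and \ref{th.green} show that $\rho$ and $W$ are the right substitutes for $\delta_D$ and its logarithm.
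\end{example}

\end{document}
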